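\documentclass[11pt,a4paper]{article}

\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumitem}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\UW}{UW}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\TMu}{T^1\tilde M}
\newcommand{\bM}{\partial\tilde M}
\newcommand{\dd}{\mathrm{d}}

\title{Large scale rigidity of horospheres on negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

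\begin{document}
\setlength{\parskip}{0.5ex plus 0.5ex minus 0.2ex}
\maketitle

\begin{abstract}
On a compact negatively curved manifold of dimension at least $3$, we prove that a horosphere whose balls grow uniformly at most like Euclidean balls forces the curvature to be constant, and that a horosphere quasi-isometric to a group forces the manifold to be locally symmetric. Consequently, only locally symmetric spaces have an analogue of the horocyclic flow. In dimension $3$ and variable curvature, we show that the quasi-isometry class of one horosphere determines the marked length spectrum up to scaling and finite covers. No pinching is assumed.
\end{abstract}

\section{Introduction}

The horocycles of a compact oriented negatively curved surface are the orbits of a flow. This flow is uniquely ergodic, by the work of H. Furstenberg \cite{Fur} in constant curvature and of B. Marcus \cite{Mar75} in variable curvature. S. Burniol Clotet extended the result to nonpositive curvature \cite{Bur1,Bur2}. His method compares two parametrizations of the horocycles: the Lebesgue one, by arc length, and the Margulis one, which is uniformly expanded by the geodesic flow. The two are comparable on long arcs.

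In higher dimension the Margulis side of this picture is well understood. Horospheres carry uniformly expanded measures and distances \cite{Ham89}, and their foliation is uniquely ergodic \cite{BM}. Much less is known about the Lebesgue side, that is, about horospheres as Riemannian manifolds. In a symmetric space they are nilpotent Lie groups. In general they are diffeomorphic to a Euclidean space and have polynomial growth, and it is natural to ask whether they still look like groups on a large scale. We show in this article that they never do.

Throughout, $M$ is a compact connected boundaryless $C^\infty$ Riemannian manifold of negative sectional curvature and dimension $n\ge3$. A horosphere of the universal cover $\tilde M$ is always equipped with its induced Riemannian metric, whose balls are denoted by $B(x,r)$.

\begin{theoremalpha}\label{A}
Let $H$ be any horosphere of $\tilde M$. If the curvature of $M$ is not constant, then
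$$\lim_{r\to\infty}\ \sup_{x\in H}\frac{\vol B(x,r)}{r^{n-1}}=\infty .$$
\end{theoremalpha}

In particular, if one horosphere is quasi-isometric to $\reals^{n-1}$, then the curvature is constant. The other symmetric spaces are characterized in a similar way.

\begin{theoremalpha}\label{B}
The manifold $M$ is locally symmetric if and only if some horosphere of $\tilde M$ is quasi-isometric to a finitely generated group or to a connected Lie group.
\end{theoremalpha}

It follows that the horospheres are the orbits of a continuous Lie group action, on the frame bundle or on any other compact space over $T^1M$, only if $M$ is locally symmetric (Corollary \ref{flows}).

The next result describes what replaces Euclidean growth. We say that $M$ has \emph{symmetric type $X$} if it is homotopy equivalent to a compact manifold covered by the negatively curved symmetric space $X$. By the geometrization theorem, if $n=3$ then $M$ always has symmetric type $\mathbb H^3$. We write $Q(X)$ for the degree of growth of the horospheres of $X$, so that $Q(\mathbb H^n)=n-1$.

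\begin{theoremalpha}\label{C}
There is a number $Q=Q(M)$ with the following properties.
\begin{enumerate}[label={(\roman*)}]
\item For every $v\in\TMu$, the balls of the unstable horosphere of $v$ satisfy $\vol B(v,r)\ge r^{Q-o(1)}$ as $r\to\infty$. For any fully supported ergodic probability measure of the geodesic flow, almost every $v$ satisfies $\vol B(v,r)=r^{Q+o(1)}$.
\item If $M$ has symmetric type $X$, then $Q\ge Q(X)$, with equality if and only if $M$ is locally symmetric.
\end{enumerate}
\end{theoremalpha}

If the curvature lies in $[-b^2,-1]$, then $Q\le(n-1)b$. So a small perturbation of a hyperbolic metric has either constant curvature or a growth exponent which is not an integer.

Finally, we determine when two manifolds of symmetric type have quasi-isometric horospheres. This covers all pairs of $3$-manifolds.

\begin{theoremalpha}\label{D}
Let $M_1$ and $M_2$ be as above and of symmetric type. Some horosphere of $\tilde M_1$ is quasi-isometric to some horosphere of $\tilde M_2$ if and only if one of the following holds:
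\begin{enumerate}[label={(\roman*)}]
\item $M_1$ and $M_2$ are locally symmetric, with homothetic universal covers;
\item $M_1$ and $M_2$ have finite covers with proportional marked length spectra.
\end{enumerate}
\end{theoremalpha}

Theorem \ref{D} is a higher-dimensional counterpart of the rigidity theorems for horocyclic flows of M. Ratner \cite{Rat82}, B. Marcus \cite{Mar83}, and J. Feldman and D. Ornstein \cite{FO}. Those theorems start from a conjugacy of the whole flow. Here we start from a quasi-isometry of a single leaf, with no equivariance.

The intrinsic geometry of horospheres has been studied by G. Besson, G. Courtois and S. Hersonsky. They proved a Poincaré inequality on them \cite{BCH1}, and characterized constant curvature, under a pinching condition, by the holonomy of one horosphere \cite{BCH2}. Local hypotheses such as flatness can be treated with the Gauss and Riccati equations, which are of no help for large scale hypotheses. Growth exponents have been computed in some homogeneous spaces \cite{CLS}. On the boundary at infinity, the closest results are the rigidity theorems of M. Bonk and B. Kleiner \cite{BK} and of K. Kinneberg \cite{Kin}. The latter assumes a lower bound on the lengths of discrete paths in the boundary.

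The main difficulty is that no such bound is given here. The Riemannian balls of a horosphere could be very different from the balls expanded by the geodesic flow. This really happens in the negatively curved homogeneous space $\dd t^2+e^{2t}\dd x^2+e^{4t}\dd y^2$, which has flat horospheres and is not symmetric. Our key step, Proposition \ref{key}, uses the cocompact group to show that at every scale the two kinds of balls are comparable somewhere. It is inspired by the cut point problem for boundaries of hyperbolic groups \cite{BeM,Bow} and by the invariant equivalence relations of \cite{BoK}. For Theorem \ref{A}, we combine it with the equidistribution of horospheres and with the relation between volume and Urysohn width \cite{Guth,LLNR,Pap}. We then identify the manifold by means of known theorems, which are stated where they are used.

We do not know whether $Q\ge n-1$ for every $M$, nor whether the assumption of symmetric type is needed in Theorem \ref{D}. The case of nonpositive curvature is not treated.

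The paper is organized as follows. Section \ref{S2} introduces the distances and measures on the horospheres. In Section \ref{S3} we compare the two kinds of balls, and in Section \ref{S4} we complete the proof of Theorem \ref{C}. Theorems \ref{A} and \ref{B} are proved in Section \ref{S5}, and Theorem \ref{D} in Section \ref{S6}.

\section{On the distances and the measures on the horospheres}\label{S2}

We first fix the notation and recall some standard facts, for which we refer to \cite{HIH,Bou,HP,Rob}. The letters $c$ and $C$ denote positive constants that may change from line to line. We write $f\asymp g$ when $cf\le g\le Cf$.

\subsection{Geometry of negatively curved manifolds}

We rescale the metric so that the curvature lies in $[-b^2,-1]$. Let $\Gamma$ be the covering group, $g_t$ the geodesic flow and $h$ its topological entropy. A vector $v\in\TMu$ has endpoints $v_-,v_+\in\bM$. We identify a horosphere with the set of its outer unit normal vectors, and write $H(v)$ for the one containing $v$. Its center is $v_-$. The map $w\mapsto w_+$ further identifies $H(v)$ with $\bM\setminus\{v_-\}$. Every horosphere projects onto a dense subset of $T^1M$ \cite{Ebe}.

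Let $d$ denote the Riemannian distance within a horosphere. For $t\ge0$,
\begin{equation}\label{exp}
e^t d(v,w)\le d(g_tv,g_tw)\le e^{bt}d(v,w).
\end{equation}
The volume of $B(v,r)$ depends continuously on $v$. By density, the function
$$V(r)=\sup_{v\in H}\vol B(v,r)$$
does not depend on the horosphere $H$.

Fix $o\in\tilde M$ and let $\rho_o$ be the visual distance of Bourdon on $\bM$. It is at most $1$, and every point is at distance $1$ from its antipode. Let $H$ have center $\xi$, and let $\beta_H$ be the Busemann function equal to $t$ on $g_tH$. The \emph{Hamenstädt distance} on $H$ is
\begin{equation}\label{ham}
\rho_H(x,y)=e^{-\beta_H(o)}\frac{\rho_o(x,y)}{\rho_o(\xi,x)\rho_o(\xi,y)},\qquad x,y\in\bM\setminus\{\xi\}.
\end{equation}
This family of distances is $\Gamma$-invariant and satisfies $\rho_{g_tH}=e^t\rho_H$. We usually drop the index $H$, and we write $B_\rho(v,R)$ for the closed $\rho$-balls.

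By cocompactness, $d$ is bounded if and only if $\rho$ is bounded, and $d$ tends to $0$ if and only if $\rho$ does, uniformly over all horospheres. By scaling, there is a constant $\Lambda\geq 1$ such that any point of $B_\rho(v,R)$ is joined to $v$ by a path in $B_\rho(v,\Lambda R)$. The same reasons give the following compactness property:
\begin{equation}\label{blow}
\text{the pointed spaces $(H,v,e^{-t}\rho_H)$ subconverge to some $(H',v',\rho_{H'})$ as $t\to\infty$.}
\end{equation}
Indeed, it suffices to bring $g_{-t}v$ back to a compact set by $\Gamma$.

The \emph{cross-ratio}
$$[x,y,z,w]=\frac{\rho(x,y)\rho(z,w)}{\rho(x,z)\rho(y,w)}$$
is the same for $\rho_o$ and for every $\rho_H$, and it is $\Gamma$-invariant. A homeomorphism between two boundaries which distorts $[\,\cdot\,]^h$ by a bounded factor is bi-Lipschitz for the functions $\rho_o^h$. The translation length $|\gamma|$ of $\gamma\in\Gamma$ is the rate at which the $\rho_o$-distance to its attracting point decays. So such a homeomorphism preserves $h|\gamma|$ for every $\gamma$ that it conjugates into the other group.

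\subsection{The measures}

Let $\sigma$ be the Patterson--Sullivan measure, which is equivalent to the Hausdorff measure of $\rho_o$ and satisfies $\sigma(B_{\rho_o}(x,r))\asymp r^h$ for $r\le1$. The Margulis measure $\mu_H$ on $H$ is equivalent to $\sigma$, and $\mu_{g_tH}=e^{ht}\mu_H$. Hence $\mu_H(B_\rho(v,R))\asymp R^h$ for all $R>0$. Balls of unit size have both $\mu_H$-measure and volume comparable to $1$, so
\begin{equation}\label{vol}
\vol B_\rho(v,R)\asymp R^h\qquad(R\ge1).
\end{equation}
Cutting a path into pieces of unit length gives $\rho\le C(1+d)$. Thus $V(r)\le Cr^h$ for $r\ge1$.

Let $\mu_{BM}$ be the Bowen--Margulis probability measure on $T^1M$. It is ergodic and fully supported. The image by $g_t$ of a continuous compactly supported density on a horosphere equidistributes towards $\mu_{BM}$, uniformly over compact families of densities \cite{BM,Rob}. We use the following consequence. There is a constant $C$ such that, for every closed set $F\subset T^1M$ with lift $\tilde F$,
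\begin{equation}\label{equi}
\limsup_{R\to\infty}\ \sup_v\ R^{-h}\mu_{H(v)}\big(\tilde F\cap B_\rho(v,R)\big)\le C\mu_{BM}(F).
\end{equation}

\subsection{Diameters and chains}

The relation between the two distances is measured by the function
$$D(t)=\sup\{d(v,w)\mid v\in\TMu,\ w\in B_\rho(v,e^t)\},\qquad t\in\reals.$$
By (\ref{exp}), for all $t\in\reals$ and $s\ge0$,
\begin{equation}\label{Dexp}
e^sD(t)\le D(t+s)\le e^{bs}D(t).
\end{equation}
Cutting a minimizing path into pieces of $\rho$-diameter at most $1$, we get
\begin{equation}\label{sub}
d(g_sv,g_sw)\le C(1+d(v,w))D(s).
\end{equation}
Hence $D(t+s)\le CD(t)D(s)$ for $t,s\ge0$. By subadditivity, the limit $a=\lim_{t\to\infty}t^{-1}\log D(t)$ exists, it belongs to $[1,b]$, and
\begin{equation}\label{fek}
D(t)\ge ce^{at}\qquad(t\ge0).
\end{equation}

\begin{definition}
The \emph{growth exponent} of $M$ is $Q=h/a$.
\end{definition}

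Since $h\le(n-1)b$, we have $Q\le(n-1)b$, as claimed in the introduction.

For $x,y\in\bM$ distinct from the center of $H$, we denote by $d_{H,t}(x,y)$ the Riemannian distance between the corresponding points of $g_tH$. There is also a version that does not depend on a center. A \emph{$t$-chain} is a finite sequence in $\bM$ whose consecutive points are at $\rho_o$-distance at most $e^{-t}$. Let $L_t(x,y)$ be the least number of steps of a $t$-chain from $x$ to $y$.

\begin{lemma}\label{chains}
Fix a compact subset of $\tilde M$ and $\delta>0$. There is $C$ such that the following holds for all $t\ge0$ and every horosphere $H$ meeting this subset, with center $\xi$.
\begin{enumerate}[label={(\roman*)}]
\item $L_t\le C(1+d_{H,t})$ on $\bM\setminus\{\xi\}$.
\item If a $t$-chain from $x$ to $y$ has $k$ steps and avoids $B_{\rho_o}(\xi,\delta)$, then $d_{H,t}(x,y)\le Ck$.
\item $L_t(x,y)\le C(1+\rho_o(x,y)D(t))$ for all $x,y\in\bM$.
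\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{ham}), we have $\rho_o\le C\rho_H$ everywhere, and $\rho_H\le C\rho_o$ outside $B_{\rho_o}(\xi,\delta)$. For (i), cut a minimizing path of $g_tH$ into pieces of small fixed length. For (ii), each step has bounded $\rho_{g_tH}$-length, hence bounded $d_{H,t}$-length. For (iii), take a horosphere through $o$ whose center is at distance at least $1/4$ from $x$ and $y$. Then $d_{H,t}(x,y)\le D(t+\log\rho_H(x,y))\le C\rho_o(x,y)D(t)$ by (\ref{Dexp}), and we apply (i).
\end{proof}

\section{Comparison of the two families of balls}\label{S3}

By Lemma \ref{chains}, the diameter of $\bM$ for $L_t$ is at most $CD(t)$. It could a priori be much smaller, because chains may take a shortcut through the center of a horosphere. This is what happens in the homogeneous example of the introduction. We now exclude it.

\subsection{There are no shortcuts through the center}

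\begin{proposition}\label{key}
There is $c>0$ such that $\max_{x,y}L_t(x,y)\ge cD(t)$ for all $t\ge0$.
\end{proposition}

\begin{proof}
Suppose that $\max L_{t_j}=o(D(t_j))$ along a sequence $t_j$, which must tend to infinity. We will construct a function that is constant along short chains away from one point, and show that the orbit of this point under $\Gamma$ is too constrained.

\textbf{A limit function.} Choose horospheres $H_j$ and points $\eta_j,\eta_j'$ such that $\rho_{H_j}(\eta_j,\eta'_j)\le1$ and $d_{H_j,t_j}(\eta_j,\eta_j')\ge D(t_j)/2$. After applying elements of $\Gamma$ and extracting a subsequence, the two corresponding vectors of $H_j$ converge to vectors of a horosphere $H$. Let $\xi$ be its center. By (\ref{Dexp}), the functions
$$\varphi_j=d_{H_j,t_j}(\eta_j,\cdot)/D(t_j)$$
are locally bounded, and $|\varphi_j(x)-\varphi_j(y)|\le\rho_{H_j}(x,y)$ whenever $\rho_{H_j}(x,y)\le1$. We may therefore assume that they converge locally uniformly on $\bM\setminus\{\xi\}$. The limit $\varphi$ is not constant, and
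\begin{equation}\label{lip}
|\varphi(x)-\varphi(y)|\le\rho_H(x,y)\quad\text{if }\rho_H(x,y)<1.
\end{equation}

For $\gamma\in\Gamma$, the function $\varphi_\gamma=\varphi\circ\gamma^{-1}$ on $\bM\setminus\{\gamma\xi\}$ is obtained in the same way from the horospheres $\gamma H_j$. Lemma \ref{chains}(ii) gives the following property.
\begin{enumerate}
\item[($\ast$)] Suppose that, along a subsequence, we have $t_j$-chains with $o(D(t_j))$ steps which avoid a fixed neighborhood of $\gamma\xi$ and whose ends converge to $x$ and $y$. Then $\varphi_\gamma(x)=\varphi_\gamma(y)$.
\end{enumerate}

\textbf{Three points determine the center.} We claim that if $\varphi_\gamma$ and $\varphi_{\gamma'}$ are both defined and injective on a set of three points, then $\gamma\xi=\gamma'\xi$.

Assume that $\zeta=\gamma\xi$ and $\zeta'=\gamma'\xi$ are distinct, and let $x\notin\{\zeta,\zeta'\}$. Take a small $\delta>0$. By assumption, $x$ is joined to $\zeta$ by a $t_j$-chain with $o(D(t_j))$ steps. We stop this chain at its first point in $B_{\rho_o}(\zeta,\delta)\cup B_{\rho_o}(\zeta',\delta)$. Along a subsequence, these points lie in the same ball and converge to some $y$. The stopped chains avoid the other ball. By ($\ast$), either $y$ is $\delta$-close to $\zeta'$ and $\varphi_\gamma(x)=\varphi_\gamma(y)$, or $y$ is $\delta$-close to $\zeta$ and $\varphi_{\gamma'}(x)=\varphi_{\gamma'}(y)$. Letting $\delta\to0$, we obtain
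$$\varphi_\gamma(x)=\varphi_\gamma(\zeta')\quad\text{or}\quad\varphi_{\gamma'}(x)=\varphi_{\gamma'}(\zeta).$$
Each equality holds for at most one of the three points. This contradiction proves the claim.

\textbf{Three balls at small scales.} The stabilizer $\Gamma_\xi$ is trivial or cyclic, so its orbits accumulate at no more than two points of $\bM$. Since $n\ge3$, removing $\xi$ and these points leaves a connected dense set. It contains a point $x_0$ such that $\varphi$ is constant on no neighborhood of $x_0$. In this step all balls are $\rho_H$-balls.

Say that $(y,r)$ is \emph{good} if there are three points of $B_\rho(y,\Lambda r)$ whose balls of radius $r/20$ have pairwise disjoint images under $\varphi$. We claim that there are good pairs $(y_k,r_k)$ with $y_k\to x_0$ and $r_k\to0$.

Put $\omega(y,r)=\max_{z\in B_\rho(y,r)}|\varphi(z)-\varphi(y)|$, and suppose that $\omega(y,r)>0$. Let $z$ realize the maximum. On a path from $y$ to $z$ in $B_\rho(y,\Lambda r)$, there is a point $z'$ with $2\varphi(z')=\varphi(y)+\varphi(z)$. If $(y,r)$ is not good, then some $y'\in\{y,z',z\}$ satisfies
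$$\omega(y',r/20)>\omega(y,r)/10.$$
In that case we replace $(y,r)$ by $(y',r/20)$. Start this process from $(x_0,r)$ with $r<1$. If it lasts for $i$ steps, then $10^{-i}\omega(x_0,r)\le20^{-i}r$ by (\ref{lip}). So it stops, at a good pair whose point is within $2\Lambda r$ of $x_0$. Letting $r\to0$ proves the claim.

\textbf{Conclusion.} Let $H^k=g_{-\log r_k}H$, so that $\rho_{H^k}=\rho_H/r_k$, and let $v_k$ be the vector of $H^k$ pointing to $y_k$. The base points of the $v_k$ converge to $x_0$. Choose $\gamma_k\in\Gamma$ such that, along a subsequence, $\gamma_kv_k$ converges to a vector $v$ and the images by $\gamma_k$ of the three points converge to $x_1,x_2,x_3\in\bM\setminus\{v_-\}$. The images of the three balls have radius $1/20$ for $\rho_{\gamma_kH^k}$. For $k$ large they contain $x_1,x_2,x_3$ respectively, so $\varphi_{\gamma_k}$ is injective on $\{x_1,x_2,x_3\}$.

It follows that $\gamma_k\xi$ is eventually constant. Then the base points of the $v_k$ remain at bounded distance from $\Gamma_\xi o$. This is impossible, because $\Gamma_\xi o$ does not accumulate at $x_0$.
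\end{proof}

\subsection{The growth exponent}

\begin{corollary}\label{thick}
There are positive constants $\delta,\varepsilon_0,c_0,C_0$ such that the following holds for all large $t$.
\begin{enumerate}[label={(\roman*)}]
\item There are two $\rho_o$-balls of radius $\delta$ at $L_t$-distance at least $c_0D(t)$ from each other.
\item There is an open ball $O_t\subset T^1M$ of radius $\varepsilon_0$ such that, if $k\ge0$ and $g_{-t-k}v$ projects into $O_t$, then
$$B(v,c_0D(t))\subset B_\rho(v,C_0e^{t+k}).$$
\end{enumerate}
\end{corollary}

\begin{proof}
The first statement follows from Proposition \ref{key} and Lemma \ref{chains}(iii). Let $x$ and $y$ be the centers of the two balls. They are at distance at least $\delta$, so the geodesic from $x$ to $y$ meets a fixed compact set. Near this set we find a ball of $\TMu$ of fixed radius whose vectors $u$ satisfy $u_-\in B_{\rho_o}(x,\delta/2)$ and $u_+\in B_{\rho_o}(y,\delta)$. Let $O_t$ be its projection.

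By (\ref{ham}), there is $C_0$ such that every $w\in H(u)$ with $\rho(u,w)>C_0$ points into $B_{\rho_o}(x,\delta)$. For such $w$, Lemma \ref{chains}(i) gives $d(g_tu,g_tw)\ge cD(t)$. The same bound holds at time $t+k$ by (\ref{exp}). This is (ii), after decreasing $c_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(i)]
For every $v$, the ball $B(v,2D(t))$ contains $B_\rho(v,e^t)$, so its volume is at least $ce^{ht}$. Since $D(t)=e^{at+o(t)}$, this is the lower bound.

Fix a finite family of open balls of $T^1M$ such that every ball of radius $\varepsilon_0$ contains one of them. By the ergodic theorem, the backward orbit of almost every $v$ visits each of them with a positive limit frequency. So for each large $t$ there is $k=o(t)$ such that $g_{-t-k}v$ projects into $O_t$. Then $\vol B(v,c_0D(t))\le e^{ht+o(t)}$ by Corollary \ref{thick} and (\ref{vol}).
\end{proof}

\section{Manifolds of symmetric type}\label{S4}

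In this section $M$ has symmetric type $X$, so $\Gamma$ also acts cocompactly on $X$. We identify $\bM$ with $\partial X$ by the equivariant homeomorphism, which is quasi-Möbius. We put $q=Q(X)\ge2$.

\subsection{Measures on the boundary}

We rely on the following theorem of U. Hamenstädt, whose proof uses \cite{BCG}.

\begin{theorem}\cite{Ham99}\label{hamthm}
A compact negatively curved manifold with the same marked length spectrum as a compact negatively curved locally symmetric space is isometric to it.
\end{theorem}

\begin{corollary}\label{sing}
If $M$ is not locally symmetric, then $\sigma$ is singular with respect to the Lebesgue measure of $\partial X$.
\end{corollary}

\begin{proof}
The argument is classical. Both measure classes are ergodic, so they coincide if they are not singular. In that case, the invariant measure $\rho_o^{-2h}\,\sigma\otimes\sigma$ on pairs of points and its analogue for $X$ are equivalent and ergodic, hence proportional. Comparing densities shows that $[\,\cdot\,]^h$ is the same for $\tilde M$ and for $X$ almost everywhere, and then everywhere by continuity. So the marked length spectra are proportional, and Theorem \ref{hamthm} applies.
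\end{proof}

\subsection{Discrete functions on a horosphere}

Fix a horosphere $H$ of $\tilde M$, with center $\xi$. The set $\partial X\setminus\{\xi\}$ is identified with the nilpotent Iwasawa group $N$ of $X$. This is a Carnot group. We denote its Carnot--Carathéodory distance by $d_N$ and its Haar measure by $\lambda$, so that balls of radius $r$ have measure proportional to $r^q$. The identity map $(H,\rho_H)\to(N,d_N)$ is quasisymmetric, and its distortion function does not change when $H$ is replaced by $g_tH$.

A Borel function $\theta\ge0$ on $N$ is \emph{admissible} for two sets $E,F$ if its integral along every rectifiable curve from $E$ to $F$ is at least $1$. The Poincaré inequality and the Loewner property of $N$ \cite{Jer,HK} give two lower bounds for admissible functions.
\begin{enumerate}
\item[(P)] If $E$ and $F$ lie in a fixed bounded set and their measures are bounded below, then $\int_K\theta\,\dd\lambda\ge c$, where $K$ is a fixed ball.
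\item[(L)] If $E$ and $F$ are disjoint nondegenerate continua such that the ratio $d_N(E,F)/\min(\diam E,\diam F)$ is bounded above, then $\int_N\theta^q\,\dd\lambda\ge c$.
\end{enumerate}

Let $P$ be a \emph{net} of $g_tH$, that is, a maximal $1$-separated subset for $\rho=\rho_{g_tH}$. For $p\in P$, let $r_p$ be the $d_N$-distance from $B_\rho(p,1)$ to the complement of $B_\rho(p,2)$. For each fixed $R>0$, quasisymmetry shows that the balls $B_\rho(p,R)$ have $d_N$-diameter $\asymp r_p$ and measure $\asymp r_p^q$. They have bounded overlap by the estimate on $\mu_H$. For a function $u$ on $P$ we put
$$|\nabla u|(p)=\max_{p'\in P\cap B_\rho(p,10)}|u(p)-u(p')|,\qquad \theta_u=\sum_{p\in P}\frac{|\nabla u|(p)}{r_p}\mathbf 1_{B_\rho(p,2)}.$$

\begin{lemma}\label{discrete}
We have $\int\theta_u^q\,\dd\lambda\le C\sum_p|\nabla u|(p)^q$. If a rectifiable curve of $N$ has $\rho$-diameter greater than $4$ and meets $B_\rho(p,1)$ and $B_\rho(p',1)$, then the integral of $\theta_u$ along it is at least $|u(p)-u(p')|$.
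\end{lemma}

\begin{proof}
The first claim follows from the bounded overlap. Let $S$ be the set of points of $P$ whose unit ball meets the curve. For each of these points, the curve also leaves the ball of radius $2$. So the integral is at least $\sum_S|\nabla u|$. Since the curve is connected, $p$ is joined to $p'$ in $S$ by steps of length at most $2$ without repetition. The claim follows.
\end{proof}

\subsection{The lower bound on the exponent}

\begin{proof}[Proof of Theorem \ref{C}(ii)]
If $M$ is locally symmetric, then $Q=q$ by part (i). Assume that it is not, and let $H$ pass through $o$. Let $t$ be large and let $P$ be a net of $g_tH$. Consider the two balls of Corollary \ref{thick}(i), and let $u$ be the $L_t$-distance to the first one. By Lemma \ref{chains}(i), $|\nabla u|\le C$.

Let $E$ and $F$ be the concentric balls of radius $\delta/2$, with a small fixed neighborhood of $\xi$ removed. They lie in a fixed bounded subset of $N$, and their measures are bounded below. By Lemma \ref{discrete}, $\theta_u/(c_0D(t))$ is admissible for $E$ and $F$. Hence (P) gives
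\begin{equation}\label{hell}
D(t)\le C\sum_{p\in P_K}\lambda(B_\rho(p,2))^{1-1/q},
\end{equation}
where $P_K$ is the set of $p\in P$ such that $B_\rho(p,2)$ meets $K$. These balls lie in a fixed compact set $K'\subset N$. Each has $\mu_H$-measure $\asymp e^{-ht}$, so $\#P_K\le Ce^{ht}$.

Let $\varepsilon>0$. By Corollary \ref{sing}, there is a compact set $Z\subset K'$ with $\mu_H(Z)=0$ and $\lambda(K'\setminus Z)\le\varepsilon$. The balls meeting $Z$ lie in a shrinking neighborhood of $Z$, so their number is $o(e^{ht})$. The sum of the $\lambda$-measures of the other balls is at most $C\varepsilon$. Applying Hölder's inequality to each of the two families in (\ref{hell}), we get
$$D(t)\le\big(o(1)+C\varepsilon^{1-1/q}\big)e^{ht/q}.$$
Thus $D(t)=o(e^{ht/q})$. By (\ref{fek}), $a<h/q$, that is, $Q>q$.
\end{proof}

\section{Characterization of the locally symmetric spaces}\label{S5}

We return to a general manifold $M$. The next result says when the Riemannian distance is comparable, on a large scale, to a uniformly expanded one, as it always is on surfaces.

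\begin{proposition}\label{regular}
Let $q>0$ and $\alpha=h/q$. Assume that $D(t)\le C_1e^{\alpha t}$ for $t\ge0$, and that $V(R_j)\le CR_j^q$ along a sequence $R_j\to\infty$. Then
$$d(v,w)\asymp\rho(v,w)^\alpha\quad\text{whenever }\rho(v,w)\ge1.$$
In particular $Q=q$. Moreover, there is a distance on $\bM$ comparable to $\rho_o^\alpha$.
\end{proposition}

\begin{proof}
The upper bound on $d$ is the hypothesis on $D$. Define $t_j$ by $C_1e^{\alpha t_j}=R_j/3$, and suppose that $d(v,w)\le R_j/3$. A minimizing path from $v$ to $w$ contains at least $\rho(v,w)/(3e^{t_j})$ points at mutual $\rho$-distance at least $3e^{t_j}$. Their $\rho$-balls of radius $e^{t_j}$ are disjoint and lie in $B(v,R_j)$. Each has volume at least $ce^{ht_j}\ge cR_j^q$, so their number is bounded. Hence $\rho(v,w)\le C_2e^{t_j}$.

Now let $\rho(v,w)=e^t\ge1$. For $j$ large, put $s=t_j-t+\log(2C_2)\ge0$. Then $\rho(g_sv,g_sw)=2C_2e^{t_j}$. The previous paragraph and (\ref{sub}) give
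$$C_1e^{\alpha t_j}<d(g_sv,g_sw)\le C\,d(v,w)\,e^{\alpha(t_j-t)},$$
which is the lower bound.

Finally, put $d_\infty=\limsup_{t\to\infty}e^{-\alpha t}L_t$. It satisfies the triangle inequality, and $d_\infty\le C\rho_o^\alpha$ by the argument of Lemma \ref{chains}(iii). Let $r=\rho_o(x,y)>0$, and let $H$ be the horosphere through $o$ centered at the antipode of $x$. For $t$ large, a $t$-chain from $x$ to $y$ has an initial part which stays in $B_{\rho_o}(x,r/2)$ and ends at distance at least $r/4$ from $x$. By Lemma \ref{chains}(ii), it has at least $c(e^tr)^\alpha$ steps. So $d_\infty\ge c\rho_o^\alpha$.
\end{proof}

\subsection{Volume and width}

Let $m=n-1$. The \emph{Urysohn width} $\UW(Y)$ of a compact metric space $Y$ is the infimum of the numbers $w$ such that $Y$ maps continuously to a simplicial complex of dimension $m-1$ with fibers of diameter at most $w$. The \emph{content} of a subset is the infimum of $\sum r_i^m$ over its covers by balls of radii $r_i$. In a Riemannian $m$-manifold, the content is at most a dimensional constant times the volume.

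\begin{theorem}\cite{LLNR,Pap}\label{width}
There is $\varepsilon>0$, depending only on $m$, such that if every ball of radius $r$ in a compact metric space $Y$ has content at most $\varepsilon r^m$, then $\UW(Y)\le r$.
\end{theorem}

We need a version with two scales, in which the part of the manifold that is thin at the small scale is not counted.

\begin{lemma}\label{twoscale}
There are $\varepsilon_1,\varepsilon_2>0$, depending only on $m$, with the following property. Let $H$ be a complete Riemannian $m$-manifold and let $0<s\le r$. Put
$$A=\{x\in H\mid\vol B(x,s)>\varepsilon_1s^m\},$$
and let $A^s$ be the $s$-neighborhood of $A$. If $\vol(A^s\cap B(x,20r))\le\varepsilon_2r^m$ for all $x$, then every compact set $\Omega\subset H$ satisfies $\UW(\Omega)\le13r$.
\end{lemma}

\begin{proof}
For $\varepsilon_1$ small, Theorem \ref{width} applies at scale $s$ to the compact set $\Omega\setminus A$. So this set has a finite relatively open cover of multiplicity at most $m$ by sets of diameter at most $2s$. We enlarge them to open subsets of $H$ of diameter at most $3s$, keeping the multiplicity at most $m$. We then add the balls $B(p,3s)$, where $p$ runs over a maximal $2s$-separated subset of $A\cap\Omega$. This gives a finite open cover of $\Omega$.

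Embed $H$ isometrically in a Banach space. Choose a point $x_i$ in each set of the cover and a subordinate partition of unity $(\chi_i)$. The map $\phi=\sum\chi_ix_i$ moves the points of $\Omega$ by at most $6s$. Let $Y=\phi(\Omega)$.

The points that lie in none of the added balls are sent into a finite union of simplices of dimension at most $m-1$, which has content zero. The other points are sent within $9s$ of one of the points $p$. For the ball of radius $r$ about $\phi(x)$, only the points $p$ with $d(p,x)\le16r$ matter. The balls $B(p,s)$ are disjoint, lie in $A^s$ and have volume greater than $\varepsilon_1s^m$. So there are at most $\varepsilon_2r^m/(\varepsilon_1s^m)$ such points.

Every ball of radius $r$ in $Y$ thus has content at most $18^m\varepsilon_2r^m/\varepsilon_1$. For $\varepsilon_2$ small, Theorem \ref{width} gives $\UW(Y)\le r$. Composing with $\phi$, we get $\UW(\Omega)\le r+12s$.
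\end{proof}

\subsection{Euclidean growth}

We use the following theorem of Bonk and Kleiner.

\begin{theorem}\cite{BK}\label{bk}
Let $Z$ be a compact Ahlfors $m$-regular metric space of topological dimension $m$. A uniformly quasi-Möbius group action on $Z$ which is cocompact on distinct triples is quasisymmetrically conjugate to an action by Möbius transformations of $S^m$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{A}]
Assume that $V(R_j)\le CR_j^m$ along a sequence $R_j\to\infty$. We have to show that the curvature is constant. The main step is the estimate
\begin{equation}\label{goal}
D(t)^m\le Ce^{ht}\qquad(t\ge0).
\end{equation}
Suppose that it fails, and fix $\varepsilon>0$.

\textbf{Most balls are thin.} For $k_0>0$, let $F_t\subset T^1M$ be the closed set of vectors $v$ such that $g_{-t-k}v\notin O_t$ for all $k\in[0,k_0]$. Each $O_t$ contains a member of a fixed finite family of open balls. Since $\mu_{BM}$ is invariant, ergodic and fully supported, we can choose $k_0$ such that $\mu_{BM}(F_t)\le\varepsilon$ for all large $t$.

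Put $s=c_0D(t)/3$. If $v\notin\tilde F_t$, Corollary \ref{thick} gives $\vol B(v,3s)\le Ce^{h(t+k_0)}$. Since (\ref{goal}) fails, we can fix a large $t$ for which $s\ge1$ and this bound is less than $\varepsilon_1s^m$. Let $H$ be a horosphere, and define $A$ as in Lemma \ref{twoscale}. Then the $1$-neighborhood of $A^s$ in $H$ is contained in $\tilde F_t$.

\textbf{The other balls occupy little volume.} By (\ref{equi}), there is $R\geq 2$ such that
$$\mu_H(\tilde F_t\cap B_\rho(v,R))\le C\varepsilon R^h\quad\text{for all }v\in H.$$
Let $r=R_j/40$ with $j$ large, and let $x\in H$. Cover $B(x,20r+1)$ by the $\rho$-balls of radius $R$ centered on a maximal $R$-separated subset. The concentric balls of radius $R/3$ are disjoint and lie in $B(x,40r)$, so there are at most $CV(40r)R^{-h}$ of them. The volume of a set is at most a constant times the $\mu_H$-measure of its $1$-neighborhood. Hence
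$$\vol(A^s\cap B(x,20r))\le C\mu_H\big(\tilde F_t\cap B(x,20r+1)\big)\le C\varepsilon V(40r)\le C\varepsilon r^m,$$
where $C$ does not depend on $\varepsilon$.

\textbf{A contradiction.} If $\varepsilon$ was chosen small enough, Lemma \ref{twoscale} shows that all compact subsets of $H$ have width at most $13r$. On the other hand, a closed unit ball of any horosphere contains a uniformly bi-Lipschitz image of the $m$-cube. Its width is therefore bounded below, by the Lebesgue covering lemma. By (\ref{exp}), the image by $g_T$ of a unit ball of $g_{-T}H$ has width at least $ce^T$. This is a contradiction for $T$ large, and (\ref{goal}) is proved.

\textbf{Conclusion.} Proposition \ref{regular} applies with $q=m$. It gives $Q=m$ and a distance on the sphere $\bM$ comparable to $\rho_o^{h/m}$. This distance is Ahlfors $m$-regular, as the measure $\sigma$ shows, and $\Gamma$ distorts its cross-ratios by a bounded factor. The action of $\Gamma$ on distinct triples is proper and cocompact. By Theorem \ref{bk}, $M$ has symmetric type $\mathbb H^n$. Since $Q=Q(\mathbb H^n)$, Theorem \ref{C}(ii) shows that $M$ is locally symmetric, with universal cover homothetic to $\mathbb H^n$.
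\end{proof}

\subsection{Horospheres and groups}

We need two known results. The first collects theorems of Gromov, Guivarc'h, Pansu and Breuillard.

\begin{theorem}\cite{Gro,Pan83,Bre}\label{poly}
A finitely generated group or a connected Lie group of polynomial growth is quasi-isometric to a simply connected nilpotent Lie group. The balls of the latter have volume $\asymp r^q$ for $r\ge1$, and its rescalings converge to a Carnot group of Hausdorff dimension $q$.
\end{theorem}

The first part of the next statement is due to Sullivan and Tukia \cite{Tuk} in the abelian case, and to Dymarz, Fisher and Xie \cite{DFX} in general. The second part is classical in the abelian case, and is due to Capogna and Cowling \cite{CC} and Cowling and Ottazzi \cite{CO} in general.

\begin{theorem}\label{tukia}
Let $N$ be a Carnot group of dimension at least $2$.
\begin{enumerate}[label={(\roman*)}]
\item A group of uniformly quasiconformal homeomorphisms of $N\cup\{\infty\}$ which is cocompact on distinct triples is quasiconformally conjugate to a group of conformal maps, for some Carnot--Carathéodory distance.
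\item Either all conformal homeomorphisms of $N\cup\{\infty\}$ are affine and fix $\infty$, or $N$ is the Iwasawa group of a negatively curved symmetric space $X$ and they are induced by isometries of $X$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{B}]
The horospheres of a negatively curved symmetric space are isometric to nilpotent Lie groups. Conversely, suppose that a horosphere $H$ is quasi-isometric to a group as in the statement. Since $H$ has polynomial growth, so does the group. Let $q$ and the Carnot group $N$ be given by Theorem \ref{poly}.

Then $\vol B(v,r)\asymp r^q$ for $r\ge1$ and $v\in H$, hence for all $v\in\TMu$ by density. Corollary \ref{thick}(ii) and (\ref{vol}) give $D(t)^q\le Ce^{ht}$. By Proposition \ref{regular}, $Q=q$ and $1+d\asymp1+\rho^{h/q}$.

Rescale $\rho$ by $e^{-t}$ and the nilpotent group by $e^{-ht/q}$. By (\ref{blow}), Theorem \ref{poly} and the Arzelà--Ascoli theorem, the quasi-isometry subconverges to a homeomorphism $f$ from a horosphere $H'$ onto $N$ such that
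$$d_N(fx,fy)\asymp\rho_{H'}(x,y)^{h/q}.$$
In particular $N$ has dimension $n-1$. The map $f$ conjugates $\Gamma$ to a group of homeomorphisms of $N\cup\{\infty\}$ which distort cross-ratios by a bounded factor, so they are uniformly quasiconformal. This action has no global fixed point, and it is proper and cocompact on distinct triples.

By Theorem \ref{tukia}, $N$ is the Iwasawa group of a symmetric space $X$, on which $\Gamma$ acts properly and cocompactly. So $M$ has symmetric type $X$, and $Q=q=Q(X)$. We conclude by Theorem \ref{C}(ii).
\end{proof}

\begin{definition}
A \emph{horospherical flow} consists of a continuous action of a connected Lie group $G$ on a nonempty compact metric space $Y$ and a continuous map $\pi:Y\to T^1M$ with the following property. For every $y\in Y$, the map $g\mapsto\pi(gy)$ is a bijection from $G$ onto the unstable horosphere of $\pi(y)$.
\end{definition}

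\begin{corollary}\label{flows}
There is a horospherical flow over $T^1M$ if and only if $M$ is locally symmetric.
\end{corollary}

\begin{proof}
If $M=\Gamma\backslash X$, take the action of $N$ on $\Gamma\backslash\mathrm{Isom}(X)$. Conversely, consider a horospherical flow, and give $G$ a right-invariant Riemannian metric. A leaf meets a foliation chart in countably many plaques, so the bijection $f_y:g\mapsto\pi(gy)$ is continuous for the topology of the leaf. By the Baire theorem and invariance of domain, it is a homeomorphism. In particular $G$ is contractible, and $f_y$ lifts to $\TMu$ continuously in $y$, locally on $Y$.

By compactness of $Y$, the maps $f_y$ send the unit ball of $G$ to uniformly bounded sets. For each $y$, the image by $f_y$ of some sphere of $G$ avoids the closed ball of radius $2$ about $\pi(y)$. For $y'$ near $y$, the image by $f_{y'}$ of this sphere then avoids $B(\pi(y'),1)$. Since this ball is connected, its preimage lies inside the sphere. By compactness, these preimages are uniformly bounded. Applying both bounds along an orbit, we see that $f_y$ is a quasi-isometry, and Theorem \ref{B} applies.
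\end{proof}

\section{Quasi-isometries between horospheres}\label{S6}

Let $M_i$, $i=1,2$, have symmetric type $X_i$. We add the index $i$ to the objects introduced above, and put $q_i=Q(X_i)$. We first show that a quasi-isometry between horospheres respects the Hamenstädt distances. The argument is a discrete form of the proof that quasiconformal maps of Loewner spaces are quasisymmetric \cite{HK}.

\begin{proposition}\label{qi}
Let $f:H_1\to H_2$ be a quasi-isometry between horospheres of $\tilde M_1$ and $\tilde M_2$. Then, for $x,y\in H_1$,
$$1+\rho_2(fx,fy)^{h_2}\asymp1+\rho_1(x,y)^{h_1}.$$
\end{proposition}

\begin{proof}
Replacing $f$ by a quasi-inverse if necessary, we assume that $q_1\ge q_2$. Let $P_i$ be a net of $H_i$. The map $f$ and its quasi-inverse send pairs at bounded $\rho$-distance to pairs at bounded $\rho$-distance. They preserve the number of net points near a set up to a bounded factor. Moreover, any path in $H_2$ is at bounded Hausdorff distance from the image of a path in $H_1$, whose ends can be chosen among the preimages of its ends.

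\textbf{Weak quasisymmetry.} We claim that there is $L_0$ such that
\begin{equation}\label{wqs}
\rho_1(x,y)\le\rho_1(x,z)\quad\Longrightarrow\quad\rho_2(fx,fy)\le L_0\big(1+\rho_2(fx,fz)\big).
\end{equation}
Suppose that $\rho_1(x,y)\le\rho_1(x,z)$ and that $L=\rho_2(fx,fy)/(1+\rho_2(fx,fz))$ is large. Fix a large constant $C_1$, depending only on $f$, and write $|w|=d_{N_2}(fx,w)$.

By quasisymmetry, there are $s>0$ and $S>1$, with $S\to\infty$ as $L\to\infty$, and two paths $E',F'$ in $H_2$ with the following properties. The path $E'$ joins $fx$ to $fz$, and $|w|\le s$ on its $10C_1$-neighborhood for $\rho_2$. The path $F'$ joins $fy$ to infinity, and $|w|\ge Ss$ on its $10C_1$-neighborhood. For $F'$ we can take a half-orbit of the dilations of $N_2$ centered at $fx$.

Let $u(w)$ be $\log(|w|/s)/\log S$, truncated to $[0,1]$. If $p\in P_2$ and $u$ is not constant on $B_\rho(p,C_1)$, then $\rho_2(p,fx)\ge9C_1$. By quasisymmetry, $|w|\asymp|p|$ on this ball, and the oscillation of $u$ on it is at most $Cr_p/(|p|\log S)$. The sum of the $q_2$-th powers of these oscillations is therefore at most
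$$\frac{C}{(\log S)^{q_2}}\int_{cs\le|w|\le CSs}\frac{\dd\lambda_2(w)}{|w|^{q_2}}\le C(\log S)^{1-q_2}.$$
The oscillations are at most $1$ and $q_1\ge q_2$, so
\begin{equation}\label{energy}
\sum_{p\in P_1}|\nabla(u\circ f)|(p)^{q_1}\le C(\log S)^{1-q_2}.
\end{equation}

Pull $E'$ and $F'$ back to paths $E$ and $F$ in $H_1$. The path $E$ joins $x$ to $z$. The path $F$ starts at $y$ and is unbounded, and we truncate it once its diameter exceeds that of $E$. The function $u\circ f$ equals $0$ on the $1$-neighborhood of $E$ and $1$ on that of $F$.

For $S$ large, (\ref{energy}) forces $\rho_1(E,F)>4$. Then $\theta_{u\circ f}$ is admissible for $E$ and $F$, by Lemma \ref{discrete}. But $\rho_1(E,F)\le\rho_1(x,y)\le\diam E$. By quasisymmetry and (L), the left side of (\ref{energy}) is bounded below. So $S$ is bounded, and so is $L$. This proves (\ref{wqs}).

\textbf{Upper bound.} Let $R\ge1$, and let $R'$ be the infimum of $\rho_2(fx,fz)$ over the points $z$ with $\rho_1(x,z)\ge R$. The ball $B_\rho(fx,R'-C)$ lies in a bounded neighborhood of $f(B_\rho(x,R))$. Counting net points gives $R'\le CR^{h_1/h_2}$. By (\ref{wqs}),
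\begin{equation}\label{upper}
f(B_\rho(x,R))\subset B_\rho(fx,CR^{h_1/h_2}).
\end{equation}

\textbf{Lower bound.} Given $x$ and $y$, define $R$ by $R^{h_1/h_2}=1+\rho_2(fx,fy)$. Join $fx$ to $fy$ inside $B_\rho(fx,\Lambda R^{h_1/h_2})$, and pull this path back to a path from $x$ to $y$. The latter contains at least $\rho_1(x,y)/(3R)$ points whose $\rho$-balls of radius $R$ are disjoint. By (\ref{upper}), all these balls are mapped into $B_\rho(fx,CR^{h_1/h_2})$, whose volume is at most $CR^{h_1}$. So their number is bounded, and $\rho_1(x,y)\le CR$.
\end{proof}

To finish, we differentiate a limit of $f$, as in \cite{Tuk,Sch}, and apply the orbit closure theorem of Ratner. We use the two following statements.

\begin{theorem}\cite{Pan89}\label{pansu}
A quasisymmetric homeomorphism between Carnot groups of Hausdorff dimension greater than $1$ is differentiable almost everywhere, and its differential is a graded group isomorphism at almost every point.
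\end{theorem}

\begin{theorem}\cite{Rat91}\label{ratner}
Let $U$ be a connected unipotent subgroup of a connected semisimple Lie group, acting on the quotient by a lattice. The closure of every $U$-orbit is an orbit of a closed connected subgroup containing $U$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{D}]
In case (i), the horospheres are homothetic. In case (ii), the equivariant homeomorphism between the boundaries preserves $[\,\cdot\,]^h$, because the marked length spectrum determines the cross-ratio \cite{Ota}. For horospheres with corresponding centers, it therefore multiplies $\rho^h$ by a constant. Thus both it and its inverse send pairs at bounded Riemannian distance to pairs at bounded Riemannian distance. Since horospheres are geodesic spaces, it is a quasi-isometry.

Conversely, suppose that two horospheres are quasi-isometric. Let $\mathcal F_K$ be the set of homeomorphisms $\partial\tilde M_1\to\partial\tilde M_2$ which distort $[\,\cdot\,]^h$ by a factor at most $K$. It is closed among homeomorphisms, and stable under composition with $\Gamma_1$ on the right and with $\Gamma_2$ on the left.

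\textbf{Passing to a linear map.} Rescale $\rho_i$ by $e^{-t/h_i}$ in Proposition \ref{qi}. By (\ref{blow}) and the Arzelà--Ascoli theorem, we obtain a homeomorphism $F$ between two horospheres with $\rho_2(Fx,Fy)^{h_2}\asymp\rho_1(x,y)^{h_1}$. It extends to an element of some $\mathcal F_K$, and it is a quasisymmetric map from $N_1$ to $N_2$. Let $A$ be its differential at a point where Theorem \ref{pansu} applies. Since $N_1$ and $N_2$ are isomorphic, we may assume that $X_1=X_2=X$, and view $A$ as a graded automorphism of $N$ and as a homeomorphism of $\partial X$.

Let $G$ be the identity component of the isometry group of $X$. Passing to finite covers, we assume that $\Gamma_i\subset G$. By definition of the differential, $k_j'^{-1}Fk_j\to A$ uniformly on $\partial X$, for suitable products $k_j,k'_j\in G$ of translations and dilations. Write $k_j=\gamma_jl_j$ and $k_j'=\gamma_j'l_j'$, with $\gamma_j\in\Gamma_1$, $\gamma_j'\in\Gamma_2$ and $l_j,l_j'$ bounded. Along a subsequence, $l_j\to l$ and $l_j'\to l'$, and then $\gamma_j'^{-1}F\gamma_j\to l'Al^{-1}$. So $(l,l')$ belongs to the closed set
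$$\Omega=\{(k,k')\in G\times G\mid k'Ak^{-1}\in\mathcal F_K\}.$$

This set is invariant on the left by $\Gamma_1\times\Gamma_2$, and on the right by the unipotent group $U=\{(u,A(u))\mid u\in N\}$. By Theorem \ref{ratner}, it contains $(l,l')W$, where $W\supset U$ is a closed connected subgroup whose orbit in $\Gamma_1\backslash G\times\Gamma_2\backslash G$ is the closure of the $U$-orbit. The $N$-orbits are dense in the compact spaces $\Gamma_i\backslash G$, so $W$ projects onto both factors. The group $G$ is simple and has trivial center. Hence $W$ is either $G\times G$ or the graph of an automorphism of $G$.

\textbf{The case $W=G\times G$.} Then $A$ and $Ak$ belong to $\mathcal F_K$ for every $k\in G$. So every $k\in G$ distorts the cross-ratio of $\tilde M_1$ by a bounded factor, and therefore preserves the class of $\sigma_1$. The only $G$-invariant measure class on $\partial X$ is the Lebesgue class. By Corollary \ref{sing}, $M_1$ is locally symmetric. The same holds for $M_2$, and we are in case (i).

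\textbf{The case of a graph.} The automorphism is the conjugation by an isometry $\iota$ of $X$. Since $W\supset U$, the map $\iota^{-1}A$ fixes $\infty$ and commutes with the left translations of $N$. So it is a right translation. For every $k\in G$ we have $(lk,l'\iota k\iota^{-1})\in\Omega$, that is,
$$l'\iota\,\big(k\,\iota^{-1}A\,k^{-1}\big)\,l^{-1}\in\mathcal F_K.$$
Taking for $k$ stronger and stronger contractions of $N$, we make the middle factor tend to the identity. Hence the isometry $\phi=l'\iota l^{-1}$ belongs to $\mathcal F_K$.

The compactness of the $W$-orbit means that $\Gamma'=\Gamma_1\cap\phi^{-1}\Gamma_2\phi$ is cocompact in $G$. So $\Gamma'$ has finite index in $\Gamma_1$, and $\phi\Gamma'\phi^{-1}$ has finite index in $\Gamma_2$. Since $\phi\in\mathcal F_K$, we have $h_1|\gamma|_1=h_2|\phi\gamma\phi^{-1}|_2$ for all $\gamma\in\Gamma'$. We are in case (ii).
\end{proof}

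\begin{thebibliography}{99}
\small
\bibitem{BCG} G. Besson, G. Courtois, S. Gallot. Entropies et rigidités des espaces localement symétriques de courbure strictement négative. \emph{Geom. Funct. Anal.} 5 (1995).
\bibitem{BCH1} G. Besson, G. Courtois, S. Hersonsky. Poincaré inequality on complete Riemannian manifolds with Ricci curvature bounded below. \emph{Math. Res. Lett.} 25 (2018).
\bibitem{BCH2} G. Besson, G. Courtois, S. Hersonsky. Rigidity of flat holonomies. \emph{Ergodic Theory Dynam. Systems} (2025).
\bibitem{BeM} M. Bestvina, G. Mess. The boundary of negatively curved groups. \emph{J. Amer. Math. Soc.} 4 (1991).
\bibitem{BK} M. Bonk, B. Kleiner. Rigidity for quasi-Möbius group actions. \emph{J. Differential Geom.} 61 (2002).
\bibitem{Bou} M. Bourdon. Structure conforme au bord et flot géodésique d'un CAT($-1$)-espace. \emph{Enseign. Math.} 41 (1995).
\bibitem{BoK} M. Bourdon, B. Kleiner. Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups. \emph{Groups Geom. Dyn.} 7 (2013).
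\bibitem{Bow} B. Bowditch. Treelike structures arising from continua and convergence groups. \emph{Mem. Amer. Math. Soc.} 139 (1999).
\bibitem{BM} R. Bowen, B. Marcus. Unique ergodicity for horocycle foliations. \emph{Israel J. Math.} 26 (1977).
\bibitem{Bre} E. Breuillard. Geometry of locally compact groups of polynomial growth and shape of large balls. \emph{Groups Geom. Dyn.} 8 (2014).
\bibitem{Bur1} S. Burniol Clotet. Unique ergodicity of horocyclic flows on nonpositively curved surfaces. arXiv:2106.11572.
\bibitem{Bur2} S. Burniol Clotet. Unique ergodicity of the horocycle flow of a higher genus compact surface with no conjugate points and continuous Green bundles. arXiv:2209.03593.
\bibitem{CC} L. Capogna, M. Cowling. Conformality and $Q$-harmonicity in Carnot groups. \emph{Duke Math. J.} 135 (2006).
\bibitem{CLS} G. Courtois, P. Lessa, E. Sequeira. Volume growth of horospheres in diagonalizable Heintze groups. Preprint.
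\bibitem{CO} M. Cowling, A. Ottazzi. Conformal maps of Carnot groups. \emph{Ann. Acad. Sci. Fenn. Math.} 40 (2015).
\bibitem{DFX} T. Dymarz, D. Fisher, X. Xie. A Tukia-type theorem for nilpotent Lie groups and quasi-isometric rigidity of solvable groups. \emph{Adv. Math.} (2025).
\bibitem{Ebe} P. Eberlein. Geodesic flows on negatively curved manifolds II. \emph{Trans. Amer. Math. Soc.} 178 (1973).
\bibitem{FO} J. Feldman, D. Ornstein. Semirigidity of horocycle flows over compact surfaces of variable negative curvature. \emph{Ergodic Theory Dynam. Systems} 7 (1987).
\bibitem{Fur} H. Furstenberg. The unique ergodicity of the horocycle flow. \emph{Lecture Notes in Math.} 318 (1973).
\bibitem{Gro} M. Gromov. Groups of polynomial growth and expanding maps. \emph{Publ. Math. IHÉS} 53 (1981).
\bibitem{Guth} L. Guth. Volumes of balls in Riemannian manifolds and Uryson width. \emph{J. Topol. Anal.} 9 (2017).
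\bibitem{Ham89} U. Hamenstädt. A new description of the Bowen--Margulis measure. \emph{Ergodic Theory Dynam. Systems} 9 (1989).
\bibitem{Ham99} U. Hamenstädt. Cocycles, symplectic structures and intersection. \emph{Geom. Funct. Anal.} 9 (1999).
\bibitem{HK} J. Heinonen, P. Koskela. Quasiconformal maps in metric spaces with controlled geometry. \emph{Acta Math.} 181 (1998).
\bibitem{HIH} E. Heintze, H.-C. Im Hof. Geometry of horospheres. \emph{J. Differential Geom.} 12 (1977).
\bibitem{HP} S. Hersonsky, F. Paulin. On the rigidity of discrete isometry groups of negatively curved spaces. \emph{Comment. Math. Helv.} 72 (1997).
\bibitem{Jer} D. Jerison. The Poincaré inequality for vector fields satisfying Hörmander's condition. \emph{Duke Math. J.} 53 (1986).
\bibitem{Kin} K. Kinneberg. Rigidity for quasi-Möbius actions on fractal metric spaces. \emph{J. Differential Geom.} 100 (2015).
\bibitem{LLNR} Y. Liokumovich, B. Lishak, A. Nabutovsky, R. Rotman. Filling metric spaces. \emph{Duke Math. J.} 171 (2022).
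\bibitem{Mar75} B. Marcus. Unique ergodicity of the horocycle flow: variable negative curvature case. \emph{Israel J. Math.} 21 (1975).
\bibitem{Mar83} B. Marcus. Topological conjugacy of horocycle flows. \emph{Amer. J. Math.} 105 (1983).
\bibitem{Ota} J.-P. Otal. Sur la géométrie symplectique de l'espace des géodésiques d'une variété à courbure négative. \emph{Rev. Mat. Iberoam.} 8 (1992).
\bibitem{Pan83} P. Pansu. Croissance des boules et des géodésiques fermées dans les nilvariétés. \emph{Ergodic Theory Dynam. Systems} 3 (1983).
\bibitem{Pan89} P. Pansu. Métriques de Carnot--Carathéodory et quasiisométries des espaces symétriques de rang un. \emph{Ann. of Math.} 129 (1989).
\bibitem{Pap} P. Papasoglu. Uryson width and volume. \emph{Geom. Funct. Anal.} 30 (2020).
\bibitem{Rat82} M. Ratner. Rigidity of horocycle flows. \emph{Ann. of Math.} 115 (1982).
\bibitem{Rat91} M. Ratner. Raghunathan's topological conjecture and distributions of unipotent flows. \emph{Duke Math. J.} 63 (1991).
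\bibitem{Rob} T. Roblin. Ergodicité et équidistribution en courbure négative. \emph{Mém. Soc. Math. Fr.} 95 (2003).
\bibitem{Sch} R. Schwartz. Symmetric patterns of geodesics and automorphisms of surface groups. \emph{Invent. Math.} 128 (1997).
\bibitem{Tuk} P. Tukia. On quasiconformal groups. \emph{J. Analyse Math.} 46 (1986).
\end{thebibliography}

\end{document}
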